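\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bE}{\mathbf{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tail}{tail}

\title{Polynomial bounds for progressions with restricted differences over abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We prove that a subset of $\F_p^N$ with no progression $x,x+d,x+2d$, where $d\in\{0,1\}^N\setminus\{\mathbf 0\}$, has density $O(N^{-c})$ for some $c=c(p)>0$. The same holds over every abelian group of odd order. This improves the bound $O((\log\log\log N)^{-c})$ of Bhangale, Khot, Liu and Minzer for a problem raised by H\k{a}z\l{}a, Holenstein and Mossel and by Green. The main ingredient is a structure theorem for convolutions over pairwise connected distributions. It gives a local inverse theorem for $3$-wise correlations in which all parameters are polynomial.
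\end{abstract}

\maketitle

\section{Introduction}

In this paper $G$ is a finite abelian group, written additively, and $J$ is a subset of $G$ containing $0$. We write $[N]=\{1,\dots,N\}$ and $\Z_n=\Z/n\Z$. Both $X\ll Y$ and $X=O(Y)$ mean that $|X|\le CY$, where $C$ may depend on the group or distribution under discussion but never on $N$.

Let $D_G(J,N)$ be the largest size of a set $A\subset G^N$ with $(A-A)\cap J^N=\{\mathbf 0\}$. This function measures how intersective the cube $J^N$ is; see L\^e's survey \cite{Le14}. The basic estimate is the following.

\begin{thm}[Alon {\cite[Theorem 5]{Le14}}]\label{thmA}
For an odd prime $p$, we have $(p-1)^N/\sqrt N\ll D_{\F_p}(\{0,1\},N)\le (p-1)^N$.
\end{thm}

Xu and Yip \cite{XY} sharpened the upper bound and extended the theorem to $J=\{0,a\}$ in an arbitrary finite abelian group. So for pairs the answer is known up to a factor $O(\sqrt N)$.

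We study the same question for three points. Define
$$
D^{(3)}_G(J,N)=\max\big\{|A| : A\subset G^N,\ \{x,x+d,x+2d\}\not\subset A \text{ for all } x\in G^N,\ d\in J^N\setminus\{\mathbf 0\}\big\}.
$$
For $J=G=\F_p$ this is the cap set problem. There Meshulam \cite{Mes} saved a factor $N$ over the trivial bound, and Ellenberg and Gijswijt \cite{EG} saved an exponential factor. Conlon, Fox and Pham \cite{CFP} recently extended the exponential saving to sets $J\subset\F_q$ with $q$ odd and $|J|>(q+1)/2$.

The hardest case is $J=\{0,1\}$, which this does not cover for any $q$. The pattern was singled out over $\F_3$ by H\k{a}z\l{}a, Holenstein and Mossel \cite{HHM}, and the problem of finding good bounds is on Green's list \cite{Green}. The density Hales--Jewett theorem \cite{FK} gives $D^{(3)}_{\F_p}(\{0,1\},N)=o(p^N)$. Bhangale, Khot and Minzer \cite{BKM} obtained a triple-logarithmic saving for $J=\{0,1,2\}$, and the same was later proved for $J=\{0,1\}$.

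\begin{thm}[Bhangale/Khot/Liu/Minzer \cite{BKLM}]\label{thmB}
For each odd prime $p$ there is $c>0$ such that, for large $N$,
$$
D^{(3)}_{\F_p}(\{0,1\},N)\ll \frac{p^N}{(\log\log\log N)^c}.
$$
\end{thm}

Our first main result removes all three logarithms.

\begin{thm}\label{main1}
Suppose that $J\subset G$ contains $0$ and an element of odd order $n\ge 3$. There are constants $c,C>0$, depending only on $n$, such that for all $N\ge1$,
$$
D^{(3)}_G(J,N)\le C\,\frac{|G|^N}{N^{c}}.
$$
In particular, $D^{(3)}_{\F_q}(\{0,1\},N)\ll q^N/N^c$ for every odd prime power $q$.
\end{thm}

Characters do not control the number of restricted progressions, so we need a substitute for the fact that a convolution of bounded functions has a summable Fourier series. We prove one in a more general setting.

Let $\mu$ be a probability distribution on a product $\Omega\times\Omega'\times\Omega''$ of finite sets, whose three marginals have full support. It is {\em pairwise connected} if the support of each two-dimensional marginal is a connected bipartite graph. For real functions $g,h$ on $(\Omega')^N,(\Omega'')^N$, put
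$$
(g*h)(x)=\E\big[g(Y)h(Z)\mid X=x\big],\qquad (X,Y,Z)\sim\mu^N .
$$
Norms, inner products and random points on powers of $\Omega$ refer to the first marginal $\pi$ of $\mu$. A {\em product function} on $\Omega^I$ is a function $\prod_{i\in I}p_i(x_i)$ with $p_i:\Omega\to\C$. For $I\subset[N]$ and $z\in\Omega^{[N]\setminus I}$, we write $f_{I,z}$ for the function on $\Omega^I$ obtained from $f:\Omega^N\to\C$ by fixing the other coordinates to be $z$. We say that $f$ has {\em complexity at most $s$ along $I$} if every $f_{I,z}$ is a sum of at most $s$ product functions, each of $L^2$-norm at most $1$. A {\em $\gamma$-random} subset contains each element independently with probability $\gamma$.

\begin{thm}\label{main2}
Let $\mu$ be pairwise connected. There is $C=C(\mu)$ such that for each $0<\epsilon\le1/2$ there is $\gamma\ge\epsilon^C$ with the following property. For all $N$ and all $g,h$ with values in $[-1,1]$, there are functions $\phi_I:\Omega^N\to\C$, for $I\subset[N]$, such that $\phi_I$ has complexity at most $\epsilon^{-C}$ along $I$, and for $\gamma$-random $I$,
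$$
\E_I\|g*h-\phi_I\|_1\le\epsilon .
$$
\end{thm}

Theorem~\ref{thmB} rests on the local inverse theorem of \cite{BKLM}, in which the density of free coordinates and the resulting correlation are exponentially small in a power of $1/\epsilon$. Theorem~\ref{main2} makes both of them polynomial.

\begin{cor}\label{inverse}
Let $\mu$ be pairwise connected. There is $C=C(\mu)$ such that for each $0<\epsilon\le 1/2$ there is $\gamma\ge\epsilon^C$ with the following property. If $f,g,h$ take values in $[-1,1]$ and $|\E f(X)g(Y)h(Z)|\ge\epsilon$, then for $\gamma$-random $I$,
$$
\E_{I,z}\max_P|\langle f_{I,z},P\rangle|\ge\epsilon^C,
$$
where $P$ ranges over the product functions on $\Omega^I$ all of whose factors have modulus $1$.
\end{cor}

The idea that product functions on random restrictions are the relevant obstructions comes from \cite{BKM,BKLM}, and the box functional of Section~\ref{prelim} is a relative of the swap norm of \cite{BKLM}. Our way of finding the product functions is different. We show that a typical restriction of $g*h$ is close to a tensor of low rank across almost every cut. We then use two tools from quantum information theory: conditioning on measurements to remove correlations, in the spirit of Brand\~ao and Harrow \cite{BH}, and the product test of Harrow and Montanaro \cite{HM}.

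Two further steps lead to Theorem~\ref{main1}. First, we show that $s$ product functions can be made nearly constant on subspaces while losing only a factor $s^{O(1)}$ in the dimension. Second, we replace the usual density increment iteration by dense models \cite{Gow,RTTV} at all scales simultaneously. Treating many obstructions at once goes back to the work of Heath-Brown \cite{HB} and Szemer\'edi \cite{Sz} on Roth's theorem.

\medskip

Section~\ref{prelim} collects the tools. Theorem~\ref{main2} and Corollary~\ref{inverse} are proved in Section~\ref{sec3}, and Theorem~\ref{main1} in Section~\ref{sec4}. Section~\ref{conclusion} lists some questions that remain.

\section{Preliminaries}\label{prelim}

\subsection{A box functional}
Let $0<\beta\le1/3$. Choose disjoint sets $S_1,S_2\subset[N]$ by placing each element, independently, in $S_1$ with probability $\beta$ and in $S_2$ with probability $\beta$. Let $x,x'\in\Omega^N$ be independent random points, and let $x^S$ agree with $x'$ on $S$ and with $x$ elsewhere. For real $F$, define
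$$
Q_\beta(F)=\E\, F(x)F(x^{S_1})F(x^{S_2})F(x^{S_1\cup S_2}).
$$
We call $u:\Omega^N\to\R$ {\em $\beta$-controlled} if $\langle F,u\rangle^4\le Q_\beta(F)$ for all $F:\Omega^N\to[-1,1]$. The $\beta$-controlled functions form a convex set.

\begin{lem}\label{CS}
If $\mu$ is pairwise connected and $\beta$ is small enough in terms of $\mu$, then $g*h$ is $\beta$-controlled for all $N$ and all $g,h$ with values in $[-1,1]$.
\end{lem}

\begin{proof}
On $L^2(\Omega)$ consider the operator $K_Y\varphi=\E[\E[\varphi(X)\mid Y]\mid X]$, and define $K_Z$ likewise. Both are positive semidefinite and fix the constants. By connectedness, there is $\lambda\in[1/2,1)$ such that their eigenvalues on functions of mean zero are at most $\lambda$. Let $\alpha\in(0,1/3]$ be a lower bound for the nonzero values of $\mu$, and let $\beta\le\alpha(1-\lambda)$.

Let $T_s$ be the operator that resamples a coordinate with probability $s$; it multiplies functions of mean zero by $1-s$. Suppose that $K$ is self-adjoint, fixes the constants, and has its other eigenvalues in $[-\lambda,\lambda]$. Expanding in a product eigenbasis gives
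\begin{equation}\label{noise}
\langle\Phi,K^{\otimes k}\Phi\rangle\le\langle\Phi,T_s^{\otimes k}\Phi\rangle\qquad(0\le s\le1-\lambda).
\end{equation}

Let $(X',Y')$ be a conditionally independent copy of $(X,Y)$ given $Z$. By Cauchy--Schwarz,
$$
\langle F,g*h\rangle^2\le\E\, F(X)F(X')g(Y)g(Y').
$$
In each coordinate, $\Pr(X_i=X_i'=a,\ Y_i=Y_i'=b)\ge\alpha\Pr(X_i=a,Y_i=b)$. So we can generate the four variables by first choosing an $\alpha$-random set $T$, on which $(X'_i,Y'_i)=(X_i,Y_i)$ has its original law, and then sampling the other coordinates from a suitable law. Condition on $T$ and on all values outside $T$. Then $F(X)F(X')=\Phi(X_T)$ for some $\Phi$, while $g(Y)g(Y')$ is a function of $Y_T$ bounded by $1$. Cauchy--Schwarz and \eqref{noise} give
$$
\langle F,g*h\rangle^4\le\E\langle\Phi,K_Y^{\otimes T}\Phi\rangle\le\E\langle\Phi,T_{\beta/\alpha}^{\otimes T}\Phi\rangle .
$$
The resampled coordinates in the last expression form a $\beta$-random set $S_2\subset[N]$.

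Now condition only on $S_2$ and on the old and new values $b,b'$ in $S_2$. Outside $S_2$, the pairs $(X_i,X_i')$ are independent, with transition operator $K=(K_Z-\beta)/(1-\beta)$. On functions of mean zero its eigenvalues lie in $[-1/2,\lambda]$. With $\Psi(a)=F(a,b)F(a,b')$, the last expression therefore equals
$$
\E\langle\Psi,K^{\otimes([N]\setminus S_2)}\Psi\rangle\le\E\langle\Psi,T_{\beta/(1-\beta)}^{\otimes([N]\setminus S_2)}\Psi\rangle=Q_\beta(F),
$$
where \eqref{noise} applies because $\beta/(1-\beta)\le1-\lambda$.
\end{proof}

\subsection{States and measurements}
Write $H_I=L^2(\Omega^I)=\bigotimes_{i\in I}L^2(\Omega)$, a complex Hilbert space. A {\em state} on $H_I$ is a positive semidefinite operator of trace $1$. For $S\subset I$, we write $\rho_S$ for the partial trace of $\rho$ over $H_{I\setminus S}$. The trace norm and Hilbert--Schmidt norm are denoted by $\|\cdot\|_{\tr}$ and $\|\cdot\|_{\HS}$; the second is at most the first.

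For a state $\rho$ and an orthogonal projection $\Pi$,
\begin{equation}\label{gentle}
\|\rho-\Pi\rho\Pi\|_{\tr}\le2\sqrt{\tr((1-\Pi)\rho)}.
\end{equation}
Indeed, $\rho-\Pi\rho\Pi=(1-\Pi)\rho+\Pi\rho(1-\Pi)$, and each term has trace norm at most $\|(1-\Pi)\rho^{1/2}\|_{\HS}\|\rho^{1/2}\|_{\HS}$.

A {\em measurement} on $H_B$ is a finite family of positive semidefinite operators $E$ with sum $1$. For an operator $\Delta$ on $H_I\otimes H_B$, let $\Delta[E]$ be the partial trace of $\Delta(1\otimes E)$ over $H_B$. If $\rho$ is a state, then $\rho[E]=q_E\rho_I^E$, where the $q_E$ form a probability distribution and the $\rho_I^E$ are states with $\sum_E q_E\rho_I^E=\rho_I$.

\begin{lem}\label{measure}
Let $\Pi\ne0$ be an orthogonal projection of rank at most $r$ on $H_B$. There is a measurement on $H_B$, depending only on $\Pi$, such that for every $I$ disjoint from $B$ and every state $\rho$ on $H_I\otimes H_B$,
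$$
\|\rho\|_{\HS}\le\|\rho_I\|_{\HS}\|\rho_B\|_{\HS}+4\sqrt{\tr((1-\Pi)\rho_B)}
+2r\Big(\sum_Eq_E\|\rho_I^E\|_{\HS}^2-\|\rho_I\|_{\HS}^2\Big)^{1/2}.
$$
\end{lem}

\begin{proof}
We may assume that the range of $\Pi$ has an orthonormal basis $e_1,\dots,e_r$. The measurement consists of $1-\Pi$ and the operators
$$
E_{abk}=\frac1{8r}(e_a+i^ke_b)(e_a+i^ke_b)^*\qquad(a,b\in[r],\ 0\le k\le3),
$$
whose sum is $\Pi$. Note that $e_ae_b^*=2r\sum_ki^kE_{abk}$.

Let $\Delta=\rho-\rho_I\otimes\rho_B$, so that $\Delta[E]=q_E(\rho_I^E-\rho_I)$. Writing $\Pi$ also for $1\otimes\Pi$, we have $\Pi\Delta\Pi=\sum_{a,b}\Delta[e_ae_b^*]\otimes e_be_a^*$. Hence
$$
\|\Pi\Delta\Pi\|_{\HS}\le2r\sum_Eq_E\|\rho_I^E-\rho_I\|_{\HS}\le2r\Big(\sum_Eq_E\|\rho_I^E\|_{\HS}^2-\|\rho_I\|_{\HS}^2\Big)^{1/2}.
$$
Finally, \eqref{gentle}, applied to $\rho$ and to $\rho_I\otimes\rho_B$, gives $\|\Delta-\Pi\Delta\Pi\|_{\HS}\le4\sqrt{\tr((1-\Pi)\rho_B)}$.
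\end{proof}

\subsection{The product test}
The next lemma is a form of the theorem of Harrow and Montanaro \cite{HM}. We include a proof; the induction in it is due to Soleimanifar and Wright \cite{SW}.

\begin{lem}\label{test}
Let $\rho$ be a state on $H_I$, and let $\zeta=1-\E_S\|\rho_S\|_{\HS}^2$, where $S$ is a uniformly random subset of $I$. There is a product function $P$ with $\|P\|_2=1$ and $\|\rho-PP^*\|_{\tr}\le8\sqrt\zeta$.
\end{lem}

\begin{proof}
On $H_I\otimes H_I$, let $W_S$ exchange the two copies of the coordinates in $S$. Then $\Gamma=\E_SW_S=\prod_{i\in I}\frac12(1+W_{\{i\}})$ is an orthogonal projection, and $\tr(\Gamma(\rho\otimes\rho))=1-\zeta$. For a unit vector $v$, let $\tau(v)=\|\Gamma(v\otimes v)\|_2^2$, and let $\omega(v)=\max|\langle v,P\rangle|^2$ over unit product functions $P$. We claim that
\begin{equation}\label{pure}
1-\tau(v)\ge\tfrac13\big(1-\omega(v)^2\big).
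\end{equation}

This is clear for $|I|\le1$. Otherwise, take a singular value decomposition $v=\sum_j\sqrt{\lambda_j}\,a_j\otimes b_j$ between one coordinate and the rest, with $\lambda_1\ge\lambda_2\ge\cdots$. Symmetrizing that coordinate turns $v\otimes v$ into
$$
\sum_j\lambda_j\,(a_j\otimes a_j)\otimes(b_j\otimes b_j)+\sum_{j<k}\frac{\sqrt{\lambda_j\lambda_k}}2\,(a_j\otimes a_k+a_k\otimes a_j)\otimes(b_j\otimes b_k+b_k\otimes b_j).
$$
These terms remain orthogonal when the other coordinates are symmetrized, so
$$
\tau(v)\le\lambda_1^2\tau(b_1)+\sum_{j>1}\lambda_j^2+\sum_{j<k}\lambda_j\lambda_k
=\frac12\Big(1+\sum_j\lambda_j^2\Big)-\lambda_1^2\big(1-\tau(b_1)\big).
$$
Since $3\lambda_2\le1+\lambda_1$, we have $\sum_j\lambda_j^2\le\lambda_1^2+\lambda_2(1-\lambda_1)\le(1+2\lambda_1^2)/3$. Also $\lambda_1\omega(b_1)\le\omega(v)$. So \eqref{pure} for $v$ follows from \eqref{pure} for $b_1$, and the claim holds by induction.

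Now let $\lambda$ be the largest eigenvalue of $\rho$, with unit eigenvector $v$. As $\Gamma\preceq\frac12(1+W_I)$, we have $\lambda\ge\tr\rho^2\ge1-2\zeta$. Moreover $1-\zeta\le\lambda^2\tau(v)+1-\lambda^2$. By \eqref{pure},
$$
\lambda\omega(v)\ge\lambda^2\omega(v)^2\ge\lambda^2-3\zeta\ge1-7\zeta .
$$
Thus some unit product function $P$ has $t:=1-\langle\rho P,P\rangle\le7\zeta$. By \eqref{gentle} with $\Pi=PP^*$, we get $\|\rho-PP^*\|_{\tr}\le2\sqrt t+t\le3\sqrt t\le8\sqrt\zeta$.
\end{proof}

\subsection{Sunflowers}
Distinct sets form a {\em sunflower} if all their pairwise intersections coincide. Deleting the common intersection leaves disjoint sets, the {\em petals}. The classical bound is enough for us.

\begin{lem}[Erd\H{o}s/Rado \cite{ER}]\label{sunflower}
Any family of more than $k!(n-1)^k$ sets of size $k$ contains a sunflower with $n$ petals.
\end{lem}

\section{Proof of Theorem~\ref{main2} and Corollary~\ref{inverse}}\label{sec3}

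By Lemma~\ref{CS}, Theorem~\ref{main2} is a special case of the following statement.

\begin{prop}\label{structure}
The conclusion of Theorem~\ref{main2} holds with any $\beta$-controlled function $u$ in place of $g*h$, with $C$ depending only on $\beta$, and $\gamma$ only on $\beta$ and $\epsilon$.
\end{prop}

All implied constants in this section are absolute. For disjoint $S_1,S_2\subset[N]$, let $\mathcal C(S_1,S_2)$ be the convex hull of the products $ab$, where $a,b:\Omega^N\to[-1,1]$, the function $a$ does not depend on the coordinates in $S_1$, and $b$ does not depend on those in $S_2$. Let $\mathcal C$ be the set of all averages
$$
v=\E_{S_1,S_2}\,v_{S_1,S_2},\qquad v_{S_1,S_2}\in\mathcal C(S_1,S_2),
$$
with $(S_1,S_2)$ distributed as in the definition of $Q_\beta$. This set is compact and convex, and its members are bounded by $1$.

\begin{lem}\label{dual}
If $u$ is $\beta$-controlled and $\epsilon>0$, then $\|u-\epsilon^{-3}v\|_1\le\epsilon$ for some $v\in\mathcal C$.
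\end{lem}

\begin{proof}
Let $F:\Omega^N\to[-1,1]$. Taking $a(x)=F(x^{S_1})$ and $b(x)=F(x^{S_2})F(x^{S_1\cup S_2})$, and averaging over $x',S_1,S_2$, we see that $Q_\beta(F)=\langle F,v\rangle$ for some $v\in\mathcal C$. By the minimax theorem,
$$
\min_{v\in\mathcal C}\|u-\epsilon^{-3}v\|_1=\max_{|F|\le1}\min_{v\in\mathcal C}\langle F,u-\epsilon^{-3}v\rangle\le\max_{t\in\R}\,(t-\epsilon^{-3}t^4)\le\epsilon.\qedhere
$$
\end{proof}

Fix $v\in\mathcal C$ and an integer $\ell\ge2$, and set
$$
k=\ell^2,\qquad r=\ell^7,\qquad T=\ell^{23},\qquad m=T+k .
$$
Let $U\subset[N]$ be $(\beta/r)$-random, let $z\in\Omega^{[N]\setminus U}$ be random, and put $\psi=v_{U,z}\in H_U$ and $\rho=\psi\psi^*$. Note that $\tr\rho\le1$. For $I\subset U$, let $\tail_j(I)$ be the sum of the eigenvalues of $\rho_I$ other than the $j$ largest. Equivalently, $\tail_j(I)$ is the squared distance from $\psi$ to the tensors of rank at most $j$ in $H_I\otimes H_{U\setminus I}$. Expectations in the next two lemmas include the choice of $U$ and $z$.

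\begin{lem}\label{lowrank}
Let $0<\theta<1$, and let $I$ be a $\theta$-random subset of $U$. Then $\E\tail_j(I)\le6/j$ for $1\le j\le r$.
\end{lem}

\begin{proof}
Write $\eta=\beta/r$. Encode $(S_1,S_2)$ by $\sigma\in\{0,1,2\}^N$, and encode $(I,U\setminus I)$ in the same way by $\sigma'$. As $\eta\le\beta$, we can couple them, independently in each coordinate, so that $I\subset S_1$ and $U\setminus I\subset S_2$.

Let $\varphi(\sigma_i)$ have mean $0$ and second moment $1$, and let $\varphi'=\E[\varphi\mid\sigma'_i]$. For $a=1,2$ we have $|\varphi'(a)|=|\varphi(a)|\le\beta^{-1/2}$. Since $\varphi'$ has mean $0$, also $|\varphi'(0)|\le\beta^{-1/2}\eta/(1-\eta)$. Hence $\E|\varphi'|^2\le2\eta/\beta=2/r$. So in one coordinate, conditional expectation has norm at most $\sqrt{2/r}$ on functions of mean zero. It fixes constants and preserves the mean, so the same bound holds for its $N$-th tensor power. Applying this at each point of $\Omega^N$ to $v'=\E[v_{S_1,S_2}\mid I,U]$, we get
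$$
\E\|v-v'\|_2^2\le2/r .
$$

The function $v'_{U,z}$ is a convex combination of products $a(x_{U\setminus I})b(x_I)$ with $|a|,|b|\le1$. Its singular values therefore sum to at most $1$, and the squares of all but the $j$ largest sum to at most $1/j$. It follows that $\tail_j(I)\le2\|\psi-v'_{U,z}\|_2^2+2/j$. Taking expectations gives $\E\tail_j(I)\le4/r+2/j\le 6/j$.
\end{proof}

We now pass from low rank across cuts to product structure in the individual coordinates. Call an operator on $H_I$ a {\em product mixture} if it is a finite sum $\sum_jp_jP_jP_j^*$, where the $P_j$ are unit product functions, $p_j\ge0$ and $\sum_jp_j\le1$.

\begin{lem}\label{mixture}
Let $I$ be a $(2/m)$-random subset of $U$. Then $\E\min_\Sigma\|\rho_I-\Sigma\|_{\tr}\ll\ell^{-1/2}$, where $\Sigma$ ranges over the product mixtures on $H_I$.
\end{lem}

\begin{proof}
Partition $U$ into blocks $B_1,\dots,B_m$, assigning the elements independently and uniformly. For each $B\subset U$, let $\Pi_B$ project onto the span of $r$ leading eigenvectors of $\rho_B$ (all of $H_B$ if its dimension is smaller). Fix the corresponding measurement from Lemma~\ref{measure}. It depends only on $\psi$ and $B$.

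Measure the blocks $B_1,\dots,B_t$. For an outcome $\bE=(E_1,\dots,E_t)$, write $\rho[E_1\otimes\dots\otimes E_t]=p_{\bE}\rho^{\bE}$, where $p_{\bE}\ge0$ and $\rho^{\bE}$ is a state on the unmeasured blocks. Then $\sum_{\bE}p_{\bE}\le1$, and
\begin{equation}\label{average}
\sum_{\bE}p_{\bE}\rho_S^{\bE}=\rho_S\qquad\text{for }S\subset B_{t+1}\cup\dots\cup B_m .
\end{equation}
We abbreviate $\E\sum_{\bE}p_{\bE}(\cdot)$ to $\E_t(\cdot)$. This is integration against a measure of mass at most $1$, so $\E_t\sqrt X\le\sqrt{\E_tX}$ for $X\ge0$.

\smallskip
{\em Step 1: choosing $t$.} For $0\le t\le T$ and $1\le j<k$, let $\Phi(t,j)=\E_t\|\rho_S^{\bE}\|_{\HS}^2\in[0,1]$, where $S$ is a union of $j$ unmeasured blocks. By symmetry it does not matter which $j$ blocks are used. By convexity, $\Phi(t,j)$ is non-decreasing in $t$. So we can fix $t<T$ such that
$$
\Phi(t+1,j)-\Phi(t,j)\le k/T\qquad\text{for all }1\le j<k .
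$$

Let $B$ be an unmeasured block, and let $S$ be a union of $j$ other unmeasured blocks, $1\le j<k$. We claim that
\begin{equation}\label{split}
\|\rho^{\bE}_{S\cup B}\|_{\HS}\le\|\rho_S^{\bE}\|_{\HS}\|\rho_B^{\bE}\|_{\HS}+\xi,\qquad\text{where }\xi\ge0\text{ and }\E_t\,\xi\le12\ell^{-7/2}.
\end{equation}
By symmetry we may take $B=B_{t+1}$. Apply Lemma~\ref{measure} to $\rho^{\bE}_{S\cup B}$. By \eqref{average} and Lemma~\ref{lowrank},
$$
\E_t\tr((1-\Pi_B)\rho_B^{\bE})=\E\tail_r(B)\le6/r .
$$
The expression under the second square root in Lemma~\ref{measure} has $\E_t$-average $\Phi(t+1,j)-\Phi(t,j)$. Hence $\E_t\,\xi\le4\sqrt{6/r}+2r\sqrt{k/T}\le12\ell^{-7/2}$, as claimed.

\smallskip
{\em Step 2: single blocks are nearly of rank one.} Let $R=B_{t+1}\cup\dots\cup B_{t+k}$ and
$$
X=\frac1k\sum_{j=1}^k\big(1-\|\rho^{\bE}_{B_{t+j}}\|_{\HS}\big)\in[0,1].
$$
Using \eqref{split} $k-1$ times, we find $\xi'\ge0$ with $\E_t\,\xi'\le12\ell^{-3/2}$ such that
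$$
\|\rho_R^{\bE}\|_{\HS}\le\prod_{j=1}^k\|\rho^{\bE}_{B_{t+j}}\|_{\HS}+\xi'\le e^{-kX}+\xi'.
$$
In the other direction, let $\Pi$ project onto the span of $\ell$ leading eigenvectors of $\rho_R$, and put $Y=\tr((1-\Pi)\rho_R^{\bE})$. Then $1-Y\le\sqrt\ell\,\|\rho_R^{\bE}\|_{\HS}$ by Cauchy--Schwarz, and $\E_tY\le6/\ell$ by \eqref{average} and Lemma~\ref{lowrank}. If $X>1/\ell$, these inequalities give $1\le Y+\sqrt\ell\,(e^{-\ell}+\xi')$. In every case, therefore,
$$
X\le1/\ell+Y+\sqrt\ell\,(e^{-\ell}+\xi'),
$$
and so $\E_tX\ll1/\ell$. By symmetry,
\begin{equation}\label{nearpure}
\E_t\big(1-\|\rho^{\bE}_{B_{t+1}}\|_{\HS}^2\big)\le2\,\E_tX\ll1/\ell .
\end{equation}

\smallskip
{\em Step 3: the product test.} Take $I=B_{t+1}\cup B_{t+2}$. Given $\psi$, $B_1,\dots,B_t$ and $I$, the numbers $p_{\bE}$ and the states $\rho_I^{\bE}$ are determined, and $B_{t+1}$ is a uniformly random subset of $I$. So Lemma~\ref{test} and \eqref{nearpure} give unit product functions $P_{\bE}$ with
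$$
\E_t\|\rho_I^{\bE}-P_{\bE}P_{\bE}^*\|_{\tr}\ll\ell^{-1/2}.
$$
By \eqref{average}, the product mixture $\Sigma=\sum_{\bE}p_{\bE}P_{\bE}P_{\bE}^*$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{structure}]
Let $v$ be given by Lemma~\ref{dual}. Let $I$ be as in Lemma~\ref{mixture}, and let $\Sigma=\sum_jp_jP_jP_j^*$ attain the minimum there. Then $I$ is a $\gamma$-random subset of $[N]$, where $\gamma=2\beta/(rm)\ge\beta\ell^{-30}$.

For $y\in\Omega^{U\setminus I}$, write $\psi_y=\psi(\cdot,y)\in H_I$. Then $\|\psi_y\|_2\le1$ and $\rho_I=\E_y\psi_y\psi_y^*$. Put $\lambda=\ell^{-2}$ and
$$
\psi_y'=\Sigma(\Sigma+\lambda)^{-1}\psi_y=\sum_jc_jP_j,\qquad c_j=p_j\langle(\Sigma+\lambda)^{-1}\psi_y,P_j\rangle .
$$
We have $\sum_j|c_j|\le1/\lambda=\ell^2$. Moreover $\E_y\|\psi_y-\psi'_y\|_2^2=\tr(\rho_IW)$, where $W=\lambda^2(\Sigma+\lambda)^{-2}$. The operator norms of $W$ and $\Sigma W$ are at most $1$ and $\lambda$, respectively. If $\Pi$ projects onto the span of $\ell$ leading eigenvectors of $\rho_I$, then
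\begin{align*}
\tr(\rho_IW)&=\tr((1-\Pi)\rho_IW)+\tr(\Pi(\rho_I-\Sigma)W)+\tr(\Pi\Sigma W)\\
&\le\tail_\ell(I)+\|\rho_I-\Sigma\|_{\tr}+\ell\lambda .
\end{align*}
By Lemmas~\ref{lowrank} and~\ref{mixture}, the expectation of this is $O(\ell^{-1/2})$.

The function $\psi'_y$ is a convex combination of product functions of norm at most $\ell^2$. The average of $\ell^5$ independent samples from this combination has expected squared distance at most $1/\ell$ from $\psi'_y$, so some such average $\psi''_y$ is within $\ell^{-1/2}$ of $\psi_y'$. Thus $\psi''_y$ is a sum of $\ell^5$ product functions of norm at most $\ell^{-3}$, and $\E\|\psi_y-\psi_y''\|_2\ll\ell^{-1/4}$.

Take $\ell=\lceil C_0\epsilon^{-16}\rceil$ with $C_0$ a large absolute constant. For fixed $U$ and $I$, the functions $\epsilon^{-3}\psi''_y$, as $z$ and $y$ vary, define a function on $\Omega^N$ of complexity at most $\ell^5$ along $I$. Its expected $L^1$-distance from $\epsilon^{-3}v$ is at most $\epsilon$. Choosing the best $U$ for each $I$, we obtain $\phi_I$ with $\E_I\|u-\phi_I\|_1\le2\epsilon$. Replacing $\epsilon$ by $\epsilon/2$ finishes the proof.
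\end{proof}

\begin{proof}[Proof of Corollary~\ref{inverse}]
Apply Theorem~\ref{main2} with $\epsilon/2$, and put $2\delta=(\epsilon/2)^{C+1}$, with $C$ as in that theorem. Since $|\langle f,g*h\rangle|\ge\epsilon$, the largest correlation of $f_{I,z}$ with a unit product function has expectation at least $2\delta$. So with probability at least $\delta$ there is $P=\prod_{i\in I}p_i$, with all $\|p_i\|_2=1$, such that $|\langle f_{I,z},P\rangle|\ge\delta$. In that case $\prod_i\|p_i\|_1=\|P\|_1\ge\delta$.

Write $p_i=|p_i|q_i$ with $|q_i|=1$. Let $I'$ be a $(\delta^3/8)$-random subset of $I$, and put $P'=\prod_{i\in I'}p_i$ and $P''=\prod_{i\in I'}q_i$. Then
$$
\E_{I'}\|P'-P''\|_2^2=2\,\E_{I'}\Big(1-\prod_{i\in I'}\|p_i\|_1\Big)\le\frac{\delta^3}4\log\frac1\delta\le\frac{\delta^2}4 .
$$
For random $y\in\Omega^{I\setminus I'}$, Cauchy--Schwarz gives $\E_y|\langle f_{I',(y,z)},P'\rangle|^2\ge\delta^2$. Hence $\E_{I',y}|\langle f_{I',(y,z)},P''\rangle|^2\ge\delta^2/4$. So, with $I'$ as the random set, the expectation in the corollary is at least $\delta^3/4$.
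\end{proof}

\section{Proof of Theorem~\ref{main1}}\label{sec4}

Let $a\in J$ have odd order $n\ge3$. Splitting $G^N$ into cosets of $\langle a\rangle^N$, we may assume that $G=\Z_n$ and $J=\{0,1\}$. We take $\Omega=\Z_n$ with the uniform measure. Implied constants in this section depend only on $n$.

A {\em subspace} of dimension $k$ in $\Z_n^M$ is a set
$$
\big\{x+t_1\mathbf 1_{B_1}+\dots+t_k\mathbf 1_{B_k}:t\in\Z_n^k\big\},
$$
where $B_1,\dots,B_k\subset[M]$ are disjoint and non-empty. The parametrization by $t$ sends subspaces to subspaces of the same dimension. It also sends progressions with difference in $\{0,1\}^k\setminus\{\mathbf 0\}$ to progressions with difference in $\{0,1\}^M\setminus\{\mathbf 0\}$.

The next proposition plays the role of Dirichlet's approximation theorem. It is essential that the loss of dimension is polynomial in $s$ and independent of $M$.

\begin{prop}\label{dirichlet}
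There is $C_1=C_1(n)\ge1$ with the following property. Let $\phi=P_1+\dots+P_s$ be a sum of product functions on $\Z_n^M$, where $M\ge(2s)^{2C_1}$. Then there is a random subspace $V\subset\Z_n^M$ such that, if $x,x'$ are independent uniform points of $V$,
\begin{enumerate}[(a)]
\item the law of $x$ is within total variation distance $1/M$ of the uniform law on $\Z_n^M$;
\item $\Pr\big(\dim V<M/(2s)^{C_1}\big)\ll M^{-1/2}$;
\item $\E\min\{1,|\phi(x)-\phi(x')|\}\ll M^{-1}\big(1+\sum_j\|P_j\|_2\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $k=53sn$ and $w=nk$. By taking $C_1$ large, we may assume that $M$ exceeds any fixed power of $nw$. Discard any $P_j$ that is zero, and write $P_j/\|P_j\|_2=\prod_ip_{ji}(x_i)$ with $\|p_{ji}\|_2=1$. Replace every value of $p_{ji}$ of modulus less than $M^{-4}$ by $M^{-4}$. This gives a product function
$$
\tilde P_j(x)=\exp\Big(\sum_i\varphi_{ji}(x_i)\Big),\qquad|\varphi_{ji}|\le M,
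$$
which satisfies
\begin{equation}\label{perturb}
\big\|\tilde P_j-P_j/\|P_j\|_2\big\|_2\le(1+2M^{-4})^M-1\le3M^{-3}.
\end{equation}
For non-empty $B\subset[M]$, call a line $\{b+t\mathbf 1_B:t\in\Z_n\}\subset\Z_n^B$ {\em balanced} if, for each $j$, the values of $\sum_{i\in B}\varphi_{ji}(x_i)$ at any two points of the line differ by at most $M^{-4}$.

\smallskip
{\em Step 1: every $W\subset[M]$ of size $\lceil\sqrt M\rceil$ contains a set $B$ with $|B|\le w$ that carries a balanced line.} To a set $Y\subset W$ attach the $sn$ numbers $\varphi_{j,Y}(t)=\sum_{i\in Y}\varphi_{ji}(t)$. For $|Y|=k$ they lie in a disc of radius $M^2$, which can be cut into at most $M^{13}$ pieces of diameter at most $M^{-4}/n$. This sorts the $k$-subsets of $W$ into at most $M^{13sn}$ classes. As $nk^2\le M^{1/4}$,
$$
\binom{|W|}k\ge\Big(\frac{\sqrt M}k\Big)^k\ge M^{k/4}(nk)^k>M^{13sn}\,k!\,(n-1)^k .
$$
By Lemma~\ref{sunflower}, some class contains a sunflower with $n$ petals $Y_e$, indexed by $e\in\Z_n$. The petals are non-empty, and $|\varphi_{j,Y_e}(t)-\varphi_{j,Y_{e'}}(t)|\le M^{-4}/n$ for all $j,t,e,e'$.

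Let $B=\bigcup_eY_e$, and let $b$ equal $e$ on $Y_e$. Then
$$
\sum_{i\in B}\varphi_{ji}(b_i+t)=\sum_{e\in\Z_n}\varphi_{j,Y_{e-t}}(e).
$$
Changing $t$ changes each of the $n$ terms by at most $M^{-4}/n$, so the line through $b$ is balanced.

\smallskip
{\em Step 2: construction of $V$.} Let $\eta=(nw)^{-15}$. Given a line in $\Z_n^B$ with $|B|\le w$, let $F$ be the density of its uniform measure with respect to the uniform measure on $\Z_n^B$. All Fourier coefficients of $F$ have modulus at most $1$. Write $F=F^{\rm low}+F^{\rm high}$, where $F^{\rm low}$ collects the frequencies with at most $15$ nonzero entries. There are at most $(nw)^{15}$ such frequencies. So $1-\eta F^{\rm low}$ is real and non-negative, and it has mean $1-\eta$.

We build $V$ as a Cartesian product in $\lfloor M/(2w)\rfloor$ rounds. In each round, let $R$ be the set of coordinates not used so far; then $|R|\ge M/2$. Choose a uniformly random $W\subset R$ of size $\lceil\sqrt M\rceil$, and take $B\subset W$ and a balanced line, with density $F_W$, from Step 1. With probability $\eta$, the factor of $V$ on $B$ is this line. Otherwise it is a single point of $\Z_n^B$, drawn with density $(1-\eta F_W^{\rm low})/(1-\eta)$. After the last round, fix the unused coordinates uniformly at random.

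The dimension of $V$ is binomial with mean $\eta\lfloor M/(2w)\rfloor$. For large $C_1$ this mean is at least $2M/(2s)^{C_1}\ge2\sqrt M$. Chebyshev's inequality gives (b).

\smallskip
{\em Step 3: proof of (a).} We compare the law of $x$ when the process is stopped just before a given round with its law when the process is stopped just after it. Condition on the earlier rounds. In the first case $x_R$ is uniform. In the second case it has density
$$
\E_W\big(\eta F_W+1-\eta F_W^{\rm low}\big)=1+\eta\,\E_WF_W^{\rm high}.
$$
Let $W'$ be an independent copy of $W$. A fixed set $S$ lies in $W'$ with probability at most $(4/\sqrt M)^{|S|}$. By Parseval's identity, and since $4nw\le M^{1/4}$,
$$
\|\E_WF_W^{\rm high}\|_2^2=\E\langle F_W^{\rm high},F_{W'}^{\rm high}\rangle
\le\E\sum_{\substack{S\subset B\cap W'\\|S|\ge16}}n^{|S|}\le\sum_{i\ge16}\Big(\frac{4nw}{\sqrt M}\Big)^i\le2M^{-4}.
$$
So each round changes the law of $x$ by at most $M^{-2}$ in total variation. There are fewer than $M$ rounds, and (a) follows.

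\smallskip
{\em Step 4: proof of (c).} By \eqref{perturb} and Markov's inequality, outside a set of uniform measure $O(s/M^2)$ we have $|\tilde P_j|\le M$ and $|\tilde P_j-P_j/\|P_j\|_2|\le M^{-2}$ for all $j$. By (a), both $x$ and $x'$ avoid this set with probability $1-O(1/M)$. Since $V$ is a product of points and of at most $M$ balanced lines, $|\tilde P_j(x')/\tilde P_j(x)-1|\le2M^{-3}$. Hence, with probability $1-O(1/M)$, we have $|P_j(x)-P_j(x')|\le4M^{-2}\|P_j\|_2$ for all $j$. This gives (c).
\end{proof}

\begin{cor}\label{transfer}
Let $\phi,s,M$ be as in Proposition~\ref{dirichlet}. Suppose that $\nu:\Z_n^M\to[0,\infty)$ has average at most $K$ on every subspace of dimension at least $M/(2s)^{C_1}$. Then for every $1$-Lipschitz function $\chi:\C\to[0,1]$,
$$
\langle\nu,\chi(\phi)\rangle\le K\,\E\chi(\phi)+O\Big(\|\nu\|_\infty\Big(M^{-1/2}+M^{-1}\sum_j\|P_j\|_2\Big)\Big).
$$
\end{cor}

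\begin{proof}
We may assume that $K\le\|\nu\|_\infty$. Up to the stated error, the left side equals $\E\,\nu(x)\chi(\phi(x))$ by (a), and this equals $\E\,\nu(x)\chi(\phi(x'))$ by (c). Given $V$, the points $x$ and $x'$ are independent. So by (b) the last expression is at most $K\,\E\chi(\phi(x'))$, again up to the stated error. Now apply (a) to $x'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $A\subset\Z_n^N$ be non-empty and contain no progression with difference in $\{0,1\}^N\setminus\{\mathbf 0\}$. The constant $c>0$ will be chosen at the end, and no implied constant will depend on it.

\smallskip
{\em Step 1: passing to an extremal subspace.} Among subspaces $V$ of positive dimension, choose one that maximizes $(\dim V)^c|A\cap V|/|V|$. It suffices to prove that $\dim V\le N_0$ for some $N_0=N_0(n)$, because then $N^c|A|/n^N\le N_0^c$. So we identify $V$ with $\Z_n^{\dim V}$, rename $\dim V$ as $N$, and assume for a contradiction that $N$ is large.

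Let $\delta$ be the density of $A$ in this space, and let $\nu=\mathbf 1_A/\delta$. By maximality,
\begin{equation}\label{spread}
\E_{x\in V'}\,\nu(x)\le(N/\dim V')^c
\end{equation}
for every subspace $V'$ of positive dimension. Taking a line through a point of $A$ shows that $\|\nu\|_\infty=1/\delta\le nN^c$.

For uniform $x\in\Z_n^N$ and $d\in\{0,1\}^N$, put
$$
\Lambda(f_1,f_2,f_3)=\E\, f_1(x)f_2(x+d)f_3(x+2d).
$$
Only $d=\mathbf 0$ contributes to $\Lambda(\nu,\nu,\nu)$, so
\begin{equation}\label{trivial}
\Lambda(\nu,\nu,\nu)=2^{-N}\delta^{-2}\le n^2N^{2c}2^{-N}.
\end{equation}

If two arguments of $\Lambda$ are fixed functions with values in $[-1,1]$, then $\Lambda$ is the inner product of the remaining argument with a convolution. Let $\mathcal D$ be the convex hull of all these convolutions, for all three positions. It is compact and symmetric, and its members are bounded by $1$. As $n$ is odd, the law of $(x_i,x_i+d_i,x_i+2d_i)$ is pairwise connected. By Lemma~\ref{CS}, there is $\beta=\beta(n)$ such that every member of $\mathcal D$ is $\beta$-controlled. Put $\|F\|_*=\max_{u\in\mathcal D}\langle F,u\rangle$. For real functions,
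\begin{equation}\label{count}
|\Lambda(F,f_2,f_3)|\le\|F\|_*\|f_2\|_\infty\|f_3\|_\infty,
\end{equation}
and likewise with $F$ in either of the other positions.

\smallskip
{\em Step 2: dense models at all scales.} Let $C_2$ be an integer at least as large as the constant of Proposition~\ref{structure}, and put $L_i=2^{C_2(i+1)}$. Choose $C_3\ge2$, depending only on $n$, such that
$$
2L_i^2(4L_i)^{2C_1}\le2^{C_3i}\qquad\text{for all }i\ge1 .
$$
Put $m=\lfloor(\log_2N)/(2C_3)\rfloor$ and $\kappa=cC_3$, and assume that $\kappa\le1/20$. Then
\begin{equation}\label{sizes}
2^{C_3m}\le\sqrt N,\qquad N^{-1/4}\le2^{-m},\qquad\|\nu\|_\infty\le n2^{2\kappa(m+1)}\ll2^{m/10}.
\end{equation}
We claim that for each $1\le j\le m$ there is a function $g_j$ with
\begin{equation}\label{model}
0\le g_j\le2^{\kappa j}\qquad\text{and}\qquad\|\nu-g_j\|_*\ll2^{-j/2}.
\end{equation}
Write $u_+=\max\{u,0\}$. The maximum of $\langle g,u\rangle$ over $0\le g\le2^{\kappa j}$ is $2^{\kappa j}\E u_+$. By the minimax theorem, it is therefore enough to show that
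\begin{equation}\label{goal}
\langle\nu,u_+\rangle\le2^{\kappa j}\,\E u_++O(2^{-j/2})\qquad\text{for all }u\in\mathcal D .
\end{equation}

Fix $u\in\mathcal D$. Apply Proposition~\ref{structure} with $\epsilon=2^{-i}$, independently for $1\le i\le m+1$. This gives random sets $I_i$ and random functions $\phi_i$ with $\E\|u-\phi_i\|_1\le2^{-i}$.

Let $1\le i\le m$, let $\phi$ be either $\phi_i$ or $\phi_{i+1}-\phi_i$, and put $I=I_i\cap I_{i+1}$, $M=|I|$ and $s=2L_i$. The set $I$ is $\gamma$-random for some $\gamma\ge L_i^{-2}$. By Chebyshev's inequality and \eqref{sizes}, we have $M\ge N/(2L_i^2)$ with probability $1-O(N^{-1/2})$. In that case,
$$
M\ge\sqrt N\,(2s)^{2C_1}\qquad\text{and}\qquad M/(2s)^{C_1}\ge2^{-C_3i}N .
$$
Each $\phi_{I,z}$ is a sum of $s$ product functions. These are restrictions of product functions of norm at most $1$, so the sum of their norms has average at most $s\le\sqrt M$ over $z$.

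By \eqref{spread}, Corollary~\ref{transfer} applies to $\nu_{I,z}$ and $\phi_{I,z}$ with $K=2^{\kappa i}$. Average over $z$ and over the random sets. The total error is $O(\|\nu\|_\infty N^{-1/4})$, so \eqref{sizes} gives
\begin{equation}\label{scale}
\E\langle\nu,\chi(\phi)\rangle\le2^{\kappa i}\,\E\chi(\phi)+O(2^{-9m/10})
\end{equation}
for every $1$-Lipschitz $\chi:\C\to[0,1]$.

Take $\chi_1(t)=\min\{1,(\Re t)_+\}$ and $\chi_2(t)=\min\{1,|t|\}$. Pointwise,
$$
u_+=\chi_1(u)\le\chi_1(\phi_j)+\sum_{i=j}^{m}\chi_2(\phi_{i+1}-\phi_i)+|u-\phi_{m+1}| .
$$
We have $\E\chi_1(\phi_j)\le\E u_++2^{-j}$ and $\E\chi_2(\phi_{i+1}-\phi_i)\le2^{1-i}$. Pairing with $\nu$ and using \eqref{scale}, we obtain
$$
\langle\nu,u_+\rangle\le2^{\kappa j}(\E u_++2^{-j})+\sum_{i=j}^m2^{\kappa i+1-i}+O(m2^{-9m/10})+2^{-m-1}\|\nu\|_\infty .
$$
By \eqref{sizes}, this proves \eqref{goal}, and hence \eqref{model}.

\smallskip
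{\em Step 3: counting.} Put $g_{m+1}=\nu$. For $1\le j\le m$, the functions $g_j$ and $g_{j+1}$ are $O(2^{j/10})$, and $\|g_{j+1}-g_j\|_*\ll2^{-j/2}$. Changing one argument at a time and using \eqref{count}, we get
$$
|\Lambda(g_{j+1},g_{j+1},g_{j+1})-\Lambda(g_j,g_j,g_j)|\ll2^{-j/2}2^{j/5}\le2^{-j/4}.
$$
Summing gives
$$
|\Lambda(\nu,\nu,\nu)-\Lambda(g_j,g_j,g_j)|\ll2^{-j/4}.
$$
Also $|\E g_j-1|\ll2^{-j/2}$, by \eqref{count} with $f_2=f_3=1$.

Fix $j=j(n)$ so that both of these differences are at most $1/20$. Then choose $c=c(n)>0$ so that $\kappa\le1/20$ and $2^{\kappa j}\le1.1$. Since $N$ is large, $j\le m$. For $t_1,t_2,t_3\in[0,1]$ we have $t_1t_2t_3\ge t_1+t_2+t_3-2$. Applying this to the values of $g_j/1.1$ yields
$$
\Lambda(g_j,g_j,g_j)\ge3\cdot1.1^2\cdot0.95-2\cdot1.1^3>0.75 .
$$
Hence $\Lambda(\nu,\nu,\nu)>0.7$. For large $N$ this contradicts \eqref{trivial}, and the theorem follows.
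\end{proof}

\section{Concluding remarks}\label{conclusion}

We end with the scope of the argument and the questions it leaves open.
\begin{itemize}
\item The coefficients $0,1,2$ were used only to check pairwise connectedness. So the same proof gives density $O(N^{-c})$ for subsets of $\Z_n^N$ that avoid $x+a_1d,\ x+a_2d,\ x+a_3d$ with $d\in\{0,1\}^N\setminus\{\mathbf 0\}$, whenever the three differences of the $a_i$ are coprime to $n$. It does not cover progressions in $\Z_n^N$ with $n$ even, or progressions of length four or more.

\item Theorem~\ref{main1} does not give an exponential saving, as Theorem~\ref{thmA} does for pairs. Such a bound would have a geometric consequence. Let $\omega=e^{2\pi i/3}$. The map $x\mapsto\sum_j3^j\omega^{x_j}$ embeds $\F_3^N$ in a disc of radius $O(3^N)$ in the triangular lattice $\Z[\omega]$. For $d\in\{0,1\}$ we have $1+\omega^{1+d}+\omega^{2+2d}=0$, so restricted progressions become equilateral triangles. By averaging over translates, a bound $D^{(3)}_{\F_3}(\{0,1\},N)\le(3-c)^N$ would give a power saving for subsets of a lattice disc with no equilateral triangle.

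\item The exponent $c$ is effective, but it is very small and we have not optimized it. It would be interesting to know whether $D^{(3)}_{\F_p}(\{0,1\},N)/p^N$ decays faster than every power of $N$.
\end{itemize}

\end{document}
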